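\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Dh}{\mathcal{D}^{\rm h}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Loop equations at arbitrary $\beta$]{Loop equations for $\beta$-ensembles at arbitrary $\beta$: uniqueness in the bulk and at the soft and hard edges}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Stieltjes transform of a $\beta$-ensemble satisfies a hierarchy of loop equations which persists under local scaling. Bourgade and Huang showed that for rational $\beta$ the bulk and soft edge hierarchies characterise the ${\rm Sine}_\beta$ and ${\rm Airy}_\beta$ processes, and conjectured that this is so for every $\beta>0$. Both parts of the conjecture are proved here. At the soft edge, the hypothesis that the solution comes from a point configuration is found to be unnecessary. A corresponding characterisation of the hard edge process is established for all $\beta>0$ and all values of the Laguerre parameter. In the bulk and at the hard edge, the unknown configuration is made to act as a source, and this yields bounded averages of characteristic polynomials which obey a maximum principle. At the soft edge, the averages are identified as recessive solutions of a linear system once a small charge has been placed at infinity.
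\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
For $\beta>0$, a $\beta$-ensemble is a random configuration of $n$ real points with probability density proportional to
\begin{equation}\label{pdf}
\prod_{j=1}^n W(x_j)\prod_{1\le j<k\le n}|x_k-x_j|^\beta .
\end{equation}
Throughout we write $\theta=\beta/2$ and $\kappa=2/\beta$. A basic example is the scaled Laguerre weight
\begin{equation}\label{lag}
W(x)=x^{\theta(\nu+1)-1}e^{-\theta x/n},\qquad x>0,\quad \nu>-1 .
\end{equation}
For $\beta=2$ and integer $\nu$, the points are then $n$ times the squared singular values of an $(n+\nu)\times n$ standard complex Gaussian matrix. Ram\'irez and Rider \cite{RR} proved that, as $n\to\infty$, any fixed number of the smallest points converge jointly in law to the lowest eigenvalues of a random differential operator. These eigenvalues are strictly positive and tend to infinity, and we call them the ${\rm Bessel}_{\beta,\nu}$ process.

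The other two standard local limits come from the weight $W(x)=e^{-\theta x^2/(2t)}$. With $t=n$ the configuration converges to the ${\rm Sine}_\beta$ process, normalised to have density $1/\pi$ \cite{VV}. With $t=n^{1/3}$, the points $x_j-2n^{2/3}$ converge to the ${\rm Airy}_\beta$ process \cite{RRV}.

For general $\beta$ these processes have no known correlation kernel, but integration by parts is always available. In the example \eqref{lag}, with $s(w)=\sum_j(x_j-w)^{-1}$, it gives
\begin{equation}\label{first}
\E\Big[ws(w)^2+(\kappa-1)ws'(w)-(\nu+1-\kappa)s(w)+1+\frac{ws(w)}n\Big]=0 .
\end{equation}
This is the first member of a hierarchy of loop equations, in which each moment of $s$ is tied to a higher one. Such hierarchies are a standard tool for global fluctuations \cite{Jo} and for local laws \cite{BMP}. The question addressed in this paper is whether their $n\to\infty$ limits determine the local statistics completely.

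Bourgade and Huang \cite{BH} recently answered this affirmatively in the bulk and at the soft edge, provided $\beta$ is rational. With $\chi$ the characteristic polynomial of the configuration, they showed that averages of $\prod_j\chi(z_j)^{\alpha_j}$, $\alpha_j\in\{1,-\theta\}$, satisfy a linear holonomic system, and they classified its solutions. For an infinite configuration the exponents must balance in each half plane, which is possible only for rational $\theta$. The statement for all $\beta>0$ is posed as a conjecture in \cite[Sect.~1.1]{BH}. The hard edge is not among the cases treated there.

Characterisations of other kinds are known. The ${\rm Sine}_\beta$ process satisfies the DLR equations \cite{DHLM} and is the unique stationary minimiser of a free energy \cite{EHL}, although it is noted in \cite{BH} that solutions of the loop equations were not known to be minimisers. The ${\rm Airy}_\beta$ line ensemble is characterised by the time evolution of its Stieltjes transform \cite{HZ}.

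Our method has a point of contact with the work of Forrester and Liu \cite{FL} on products of Ginibre matrices with a source. In their correlation kernel the source eigenvalues $a_l$ appear only through the ratio
\begin{equation}\label{ratio}
\prod_l\frac{u+a_l}{v+a_l}.
\end{equation}
The phases at the hard edge are read off from the behaviour of this ratio near the origin, and the same is true of the averaged characteristic polynomial and its reciprocal. We borrow the notion of a source. The unknown configuration $\{x_l\}$ is taken as the source, and is probed through products which resemble \eqref{ratio} with $u$ held at the origin. Specifically, we consider the averages
\begin{equation}\label{probe}
\E\prod_{a=1}^N\prod_l\Big(\frac{x_l}{x_l+y_a}\Big)^{\theta}.
\end{equation}
For $\beta=2$, \eqref{probe} is the Laplace transform of the $N\times N$ matrix $G^*{\rm diag}(1/x_l)G$ with $G$ standard complex Gaussian. Matrices of this type are familiar from the theory of ergodic invariant measures \cite{OV,BO}; see \cite{AN} for general $\beta$.

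The product in \eqref{probe} has two advantages. The exponent $N\theta$ at the origin balances the others for every real $\theta$. Moreover the product is bounded, both for $x_l,y_a>0$ and for $x_l$ real and $y_a$ imaginary. In consequence the hard edge and the bulk can be treated by a maximum principle, with no determinantal structure. At the soft edge we keep the observables of \cite{BH} and move the balancing exponent to infinity instead.

\subsection{Main results}
Some notation is needed first. Let $\mathcal N$ be the set of functions
\begin{equation}\label{nev}
s(z)=b_0+c_0z+\int_\R\Big(\frac1{x-z}-\frac{x}{1+x^2}\Big)d\mu(x),\qquad z\in\C\setminus\R,
\end{equation}
with $b_0\in\R$, $c_0\ge0$, $\mu\ge0$ and $\int(1+x^2)^{-1}d\mu<\infty$. These are the Nevanlinna functions, and $\mathcal N$ is given the topology of locally uniform convergence. Following \cite{BH}, $s$ is called \emph{particle generated} if $\mu$ is a locally finite sum of unit masses, repetitions being allowed.

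Let $\mathcal S\subset\mathcal N$ consist of the functions $\gamma+\int_{[0,\infty)}(x-z)^{-1}d\mu(x)$ with $\gamma\ge0$. Let $\mathcal S_0$ consist of those $s\in\mathcal S$ with $\int_0^1s(-y)\,dy<\infty$. A particle generated member of $\mathcal S$ lies in $\mathcal S_0$ exactly when it has no pole at the origin.

Write $s[w,z]=(s(w)-s(z))/(w-z)$, with $s[w,w]=s'(w)$. By a \emph{polynomial} we mean a polynomial in finitely many values $s(z_1),\dots,s(z_k)$. Two derivations on polynomials are specified by
\begin{equation}\label{der}
\D_ws(z)=\partial_z\,s[w,z],\qquad \Dh_ws(z)=\partial_z\big(z\,s[w,z]\big)
\end{equation}
and the Leibniz rule. The \emph{bulk} and \emph{soft edge} hierarchies are
\begin{equation}\label{loop}
\E\Big[\big(s(w)^2+(\kappa-1)s'(w)-P(w)\big)f+\kappa\D_wf\Big]=0,
\end{equation}
with $P(w)=-1$ and $P(w)=w$ respectively. These are the equations of \cite{BH}. The \emph{hard edge} hierarchy is
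\begin{equation}\label{hloop}
\E\Big[\big(ws(w)^2+(\kappa-1)ws'(w)-(\nu+1-\kappa)s(w)+1\big)f+\kappa\Dh_wf\Big]=0 .
\end{equation}
A \emph{solution} is a random $s\in\mathcal N$, or $s\in\mathcal S_0$ at the hard edge, such that $|s(i)|$ has finite moments of all orders and the equation holds for every $w$ and every polynomial $f$. All points range over $\C\setminus\R$ in \eqref{loop}, and over $\C\setminus[0,\infty)$ in \eqref{hloop}.

The averages \eqref{probe} are expressed in terms of $s$ through
\begin{equation}\label{zeta}
\zeta(z)=\exp\Big(\theta\int_0^zs(u)\,du\Big),
\end{equation}
which equals $\prod_l(1-z/x_l)^{-\theta}$ when $s(z)=\sum_l(x_l-z)^{-1}$. Our first result is that they satisfy closed linear equations. Here $\partial_a$ denotes differentiation in the $a$th variable, and difference quotients are extended to coinciding variables by continuity.

\begin{prop}\label{Ppde}
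{\rm (i)} Let $s$ solve the hard edge hierarchy. For $y_1,\dots,y_N>0$, the function $F_N(y)=\E\prod_{a=1}^N\zeta(-y_a)$ satisfies, for each $a$,
\begin{equation}\label{hpde}
\kappa^2y_a\partial_a^2F_N+\kappa\sum_{b\ne a}\frac{y_b}{y_a-y_b}(\partial_a-\partial_b)F_N-\kappa(\nu+1-\kappa)\partial_aF_N=F_N .
\end{equation}

{\rm (ii)} Let $s$ be a particle generated solution of the bulk hierarchy. Then almost surely $s$ has no pole at $0$. For nonzero real $k_1,\dots,k_N$, the function $F_N(k)=\E\prod_{a=1}^N\zeta(ik_a)$ satisfies, for each $a$,
\begin{equation}\label{bpde}
\kappa^2\partial_a^2F_N+\kappa\sum_{b\ne a}\frac{k_b}{k_a(k_a-k_b)}(\partial_a-\partial_b)F_N=F_N .
\end{equation}
\end{prop}

The main results are the following three characterisations, each valid for every real $\beta>0$.

\begin{theorem}[Bulk]\label{Tbulk}
The bulk hierarchy has, in law, exactly one particle generated solution. Its poles form the ${\rm Sine}_\beta$ process.
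\end{theorem}

\begin{theorem}[Soft edge]\label{Tsoft}
The soft edge hierarchy has, in law, exactly one solution in $\mathcal N$. This solution is particle generated, and its poles form the ${\rm Airy}_\beta$ process.
\end{theorem}

\begin{theorem}[Hard edge]\label{Thard}
For each $\nu>-1$ the hard edge hierarchy has, in law, exactly one solution in $\mathcal S_0$. This solution is particle generated, and its poles form the ${\rm Bessel}_{\beta,\nu}$ process.
\end{theorem}

Theorems \ref{Tbulk} and \ref{Tsoft} together prove the conjecture of \cite{BH}. The proofs make no distinction between rational and irrational $\beta$, and do not rely on the theorems of \cite{BH}. In Theorem \ref{Tsoft} the existence of particles is a conclusion, whereas in \cite{BH} it is a hypothesis. To our knowledge this strengthening, and Theorem \ref{Thard}, are new for rational $\beta$ as well.

\begin{remark}
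In Theorem \ref{Tbulk} the particle hypothesis cannot be dropped. The function equal to $\pm i$ in the half planes $\C_\pm$ solves the bulk hierarchy for every $\beta$.
\end{remark}

As in \cite{BH}, uniqueness gives a criterion for convergence.

\begin{corollary}\label{Cconv}
Let $s_n$ be random particle generated functions with $\sup_n\E|s_n(i)|^p<\infty$ for every $p$. Suppose that, for one of the three hierarchies, the left hand side evaluated on $s_n$ tends to zero for each $w$ and $f$. At the hard edge suppose also that $s_n\in\mathcal S_0$, and that the reciprocal of its smallest pole is tight. Then the poles of $s_n$ converge in law to the ${\rm Sine}_\beta$, ${\rm Airy}_\beta$ or ${\rm Bessel}_{\beta,\nu}$ process respectively.
\end{corollary}

Section \ref{S2} contains moment bounds and the existence of solutions. In Section \ref{S3} we derive Proposition \ref{Ppde}, and deduce Theorems \ref{Tbulk} and \ref{Thard} from it. Theorem \ref{Tsoft} is proved in Section \ref{S4}. Some explicit evaluations and open problems are collected in Section \ref{S5}.

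\section{Moment bounds and existence of solutions}\label{S2}

\subsection{Moment bounds}
We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable, and put
\[
h(z)=\frac{\im s(z)}{\im z}=c_0+\int\frac{d\mu(x)}{|x-z|^2}\le\frac{|s(z)|}{|\im z|}.
\]
The function $h(iy)$ is non-increasing in $y>0$. From \eqref{nev} and the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
|s[w,z]|\le\sqrt{h(w)h(z)},\qquad |\partial_zs[w,z]|\le\frac{\sqrt{h(w)h(z)}}{|\im z|}.
\end{equation}
It also follows from \eqref{nev} that for each compact $K\subset\C\setminus\R$
\begin{equation}\label{harnack}
\sup_{z\in K}|s(z)|\le C_K|s(i)| .
\end{equation}
For $s\in\mathcal S$ this holds for compact $K\subset\C\setminus[0,\infty)$, and $|s(i)|$ is comparable to $s(-1)$.

The next lemma uses the moment argument of \cite{BMP}, which is also the first step in \cite{BH}. We allow an extra term $\Xi$, needed in Section \ref{S4}.

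\begin{lemma}\label{Lmom}
Let $P$ be a real polynomial in $w$, and let $s\in\mathcal N$ be such that $|s(i)|$ has finite moments. Suppose that for all $w$ and all polynomials $f$
\begin{equation}\label{loopXi}
\E\Big[\big(s(w)^2+(\kappa-1)s'(w)-P(w)+\Xi(w)\big)f+\kappa\D_wf\Big]=0,
\end{equation}
where $\Xi(w)$ is random and $|\Xi(w)|\le L\sqrt{h(w)h(i)}$ for a constant $L\ge0$. For even $p\ge2$ put $\eta=|\im w|$, $X=\|s(w)^2-P(w)\|_p$ and $S=\|s(w)\|_p$. Then
\begin{equation}\label{XS}
X\le C\frac{\sqrt p\,S}{\eta}+CL\Big(\frac{S\|s(i)\|_p}{\eta}\Big)^{1/2},\qquad S^2\le X+|P(w)|,
\end{equation}
with $C$ depending only on $\beta$. In particular
\begin{equation}\label{subg}
\|s(i)\|_p\le C'\sqrt p,
\end{equation}
with $C'$ depending only on $\beta$, $L$ and a bound for $|P(i)|$.
\end{lemma}

\begin{proof}
Put $Q=s(w)^2-P(w)$ and $f=Q^{p/2-1}\bar Q^{p/2}$, which is a polynomial in $s(w)$ and $s(\bar w)$. By \eqref{cs},
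\[
|s'(w)|\le|s(w)|/\eta,\qquad |\D_wf|\le2p\,|Q|^{p-2}|s(w)|^2/\eta^2 .
\]
Equation \eqref{loopXi} and H\"older's inequality therefore give
\[
X^p\le\big(|\kappa-1|S/\eta+\|\Xi(w)\|_p\big)X^{p-1}+2\kappa p\,(S/\eta)^2X^{p-2}.
\]
Since $\|\Xi(w)\|_p\le L(S\|s(i)\|_p/\eta)^{1/2}$, the first bound in \eqref{XS} follows. The second is the triangle inequality. At $w=i$ the two combine to give $S^2\le C(1+L)\sqrt p\,S+|P(i)|$, which implies \eqref{subg}.
\end{proof}

The bound \eqref{subg} also holds at the hard edge. Indeed, for $s\in\mathcal S$ we have $0\le s'(-1)\le s(-1)$ and
\[
0\le\Dh_{-1}s(-1)=\int\frac{x\,d\mu(x)}{(x+1)^3}\le s(-1).
\]
Taking $w=-1$ and $f=s(-1)^p$ in \eqref{hloop} thus gives
\begin{equation}\label{hmom}
\E\,s(-1)^{p+2}\le C\,\E\,s(-1)^{p+1}+(1+\kappa p)\,\E\,s(-1)^p ,
\end{equation}
and by H\"older's inequality $\|s(-1)\|_{p+2}\le C\sqrt{p+2}$.

For $z,z'$ in the same component of the domain of $s$, write $I(z,z')=\int_z^{z'}s(u)\,du$.

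\begin{lemma}\label{Lext}
Suppose that \eqref{subg} holds. Then the law of $s$ is determined by the expectations of polynomials. Furthermore, each of \eqref{loop}, \eqref{hloop} and \eqref{loopXi}, if true for polynomials, remains true for $f=ge^{\ell}$. Here $\ell$ is a linear combination of integrals $I(z,z')$, $g$ is a polynomial in such integrals and in values of $s$, and
\begin{equation}\label{DI}
\D_wI(z,z')=s[w,z']-s[w,z],\qquad \Dh_wI(z,z')=z's[w,z']-z\,s[w,z].
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{subg} and \eqref{harnack}, the values of $s$ have exponential moments of every order, so their joint moments determine their joint law. For the second claim, replace the integrals by Riemann sums and the exponential by partial sums of its series. By \eqref{harnack} every term is bounded by $Ce^{C|s(i)|}$, so dominated convergence applies.
\end{proof}

\subsection{Limits of the classical ensembles}

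\begin{lemma}\label{Lclosed}
Under the hypotheses of Corollary \ref{Cconv} the sequence $s_n$ is tight, and every limit in law is a particle generated solution of the hierarchy in question.
\end{lemma}

\begin{proof}
By \eqref{harnack} and Montel's theorem, $\{|s(i)|\le M\}$ is compact in $\mathcal N$, and likewise in $\mathcal S$. This gives tightness. The expressions inside the expectations in \eqref{loop} and \eqref{hloop} are continuous in $s$ and bounded by polynomials in $|s(i)|$. Their expectations therefore pass to the limit. The map $s\mapsto\mu$ is continuous for the vague topology, in which the integer valued measures are closed, so the limit is particle generated. At the hard edge the extra hypothesis excludes a pole at the origin.
\end{proof}

\begin{prop}\label{Pexist}
The bulk, soft edge and hard edge hierarchies have particle generated solutions whose poles form the ${\rm Sine}_\beta$, ${\rm Airy}_\beta$ and ${\rm Bessel}_{\beta,\nu}$ processes respectively.
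\end{prop}

\begin{proof}
For the density \eqref{pdf}, integration by parts along a vector field $v$ reads
\[
\E\Big[\sum_jv(x_j)\frac{\partial f}{\partial x_j}+f\Big(\sum_j\frac{(vW)'(x_j)}{W(x_j)}+\beta\sum_{j<k}\frac{v(x_j)-v(x_k)}{x_j-x_k}\Big)\Big]=0 .
\]
Take $W(x)=e^{-\theta x^2/(2t)}$ and $v(x)=(x-E-w)^{-1}$ with $E$ real. The identity then says that
\[
s_n(w)=\frac{w+E}{2t}+\sum_j\frac1{x_j-E-w}
\]
satisfies \eqref{loop} with $P$ replaced by
\[
P_n(w)=\frac{(w+E)^2}{4t^2}-\frac nt+\frac{\kappa-1}{2t}.
\]
For $(t,E)=(n,0)$ we have $P_n(w)\to-1$, and for $(t,E)=(n^{1/3},2n^{2/3})$ we have $P_n(w)\to w$. Lemma \ref{Lmom} bounds the moments uniformly in $n$.

For the weight \eqref{lag} take $v(x)=x/(x-w)$, which removes the boundary term at the origin. Then $s_n(w)=\sum_j(x_j-w)^{-1}$ satisfies \eqref{hloop} with the additional term $ws_n(w)/n$ seen in \eqref{first}. The estimate \eqref{hmom} holds uniformly in $n$, and the reciprocal of the smallest point is tight by \cite{RR}.

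Lemma \ref{Lclosed} now applies in all three cases. The poles of the limits are identified by the convergence theorems of \cite{VV,RRV,RR} recalled in the Introduction.
\end{proof}

It remains to prove uniqueness in each of Theorems \ref{Tbulk}--\ref{Thard}. Corollary \ref{Cconv} will then follow from Lemma \ref{Lclosed}.

\section{The hard edge and the bulk}\label{S3}

\subsection{Averages of characteristic polynomials}
We begin with the hard edge, where the origin needs little special care.

\begin{proof}[Proof of Proposition \ref{Ppde}\,(i)]
Put $z_a=-y_a$, $s_a=s(z_a)$ and $s_a'=s'(z_a)$. For $0<\varepsilon<\min\{1,y_1,\dots,y_N\}$ let $f_\varepsilon=\exp(\theta\sum_bI(-\varepsilon,z_b))$. Then $0<f_\varepsilon\le1$, and $f_\varepsilon\to f:=\prod_b\zeta(z_b)$ as $\varepsilon\to0$. By \eqref{DI},
\[
\kappa\Dh_wf_\varepsilon=f_\varepsilon\sum_b\big(z_b\,s[w,z_b]+\varepsilon\,s[w,-\varepsilon]\big).
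\]
We have $\varepsilon s(-\varepsilon)\le s(-1)$, and $\varepsilon s(-\varepsilon)\to0$ because $s\in\mathcal S_0$. Hence $\varepsilon s[w,-\varepsilon]\to0$ in $L^1$. Using $f_\varepsilon$ in \eqref{hloop} with $w=z_a$, and letting $\varepsilon\to0$, we obtain
\[
\E\Big[f\Big(z_a(s_a^2+\kappa s_a')-(\nu+1-\kappa)s_a+1+\sum_{b\ne a}z_b\,s[z_a,z_b]\Big)\Big]=0 .
\]
Since $\partial_af=-\theta s_af$ and $\partial_a^2f=\theta^2(s_a^2+\kappa s_a')f$, this is \eqref{hpde}. Here and below, differentiation under the expectation is justified by \eqref{harnack}.
\end{proof}

In the bulk the same computation produces a term involving $s(0)$. This term will be removed using translation invariance, which is not assumed and must be derived. The argument is of Mermin--Wagner type \cite{MW}.

\begin{lemma}\label{Ltrans}
If $s$ solves the bulk hierarchy, then $s(\cdot+x)$ has the same law as $s$ for every real $x$.
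\end{lemma}

\begin{proof}
For $\im w\ge1/2$ put $\delta(w)=s(w)-i$. Since $|s(w)+i|\ge1$, we have $|\delta|\le|s^2+1|$. Then \eqref{XS} with $L=0$ gives $\|\delta(w)\|_p\le C_p/\im w$, and Cauchy's formula gives $\|\delta'(iy)\|_p\le C_py^{-2}$ for $y\ge1$. As $s^2+1=2i\delta+\delta^2$, the hierarchy implies
\begin{equation}\label{lin}
\big|2i\,\E[f\delta(iy)]+\kappa\,\E[\D_{iy}f]\big|\le C\|f\|_2\,y^{-2},\qquad y\ge1,
\end{equation}
for every $f$ admitted by Lemma \ref{Lext}.

Let $Z_R=\int_1^R\delta(iy)\,dy$, and first take $f=\bar Z_R$. By \eqref{DI},
\[
|\D_{iy}\bar Z_R|=\big|s[iy,-iR]-s[iy,-i]\big|\le\frac{2|s(iy)|+|s(iR)|+|s(i)|}{y},
\]
whose expectation is at most $C/y$. Integrating \eqref{lin} over $1\le y\le R$ gives $\|Z_R\|_2^2\le C\|Z_R\|_2+C\log R$. Hence $\|Z_R\|_2=\mathcal O(\sqrt{\log R})$ as $R\to\infty$.

Next take a polynomial $f=g$, and let $\partial$ be the derivation with $\partial s(z)=s'(z)$. From
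\begin{equation}\label{Dfar}
\D_ws(z)=\frac{s[w,z]-s'(z)}{w-z}
\end{equation}
we see that $\E[\D_{iy}g]=-\E[\partial g]/(iy)+\mathcal O(y^{-2})$. Integrating \eqref{lin} now gives
\[
\E[gZ_R]=-\tfrac\kappa2\,\E[\partial g]\log R+\mathcal O(1).
\]
The left hand side is $\mathcal O(\sqrt{\log R})$, so $\E[\partial g]=0$. Since this holds for all polynomials, $\E\,g(s(\cdot+x))$ does not depend on $x$. Lemma \ref{Lext} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Ppde}\,(ii)]
By Lemma \ref{Ltrans}, $\E\mu$ is a multiple $\lambda$ of Lebesgue measure, and $\lambda<\infty$ because $\E\im s(i)<\infty$. In particular there is almost surely no pole at $0$.

Put $z_a=ik_a$ and $s_a=s(z_a)$. For $0<\varepsilon<\min_a|k_a|$ put
\[
\varepsilon_b=i\varepsilon\sgn k_b,\qquad f_\varepsilon=\exp\Big(\theta\sum_bI(\varepsilon_b,z_b)\Big).
\]
Then $f_\varepsilon\to f:=\prod_b\zeta(z_b)$ almost surely, and
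\begin{equation}\label{mod}
|f_\varepsilon|=\exp\Big(-\theta\sum_b\int_\varepsilon^{|k_b|}\im s(iy)\,dy\Big)\le1 .
\end{equation}
Using $f_\varepsilon$ in \eqref{loop} with $w=z_a$ gives
\begin{equation}\label{beps}
\E\Big[f_\varepsilon\Big(s_a^2+\kappa s_a'+1+\sum_{b\ne a}s[z_a,z_b]-\sum_b\frac{s_a-s(\varepsilon_b)}{z_a-\varepsilon_b}\Big)\Big]=0 .
\end{equation}
We need the limits of $\E[f_\varepsilon s(\pm i\varepsilon)]$. Differentiating $\E f_\varepsilon(s(\cdot+x))$ at $x=0$ and using Lemma \ref{Ltrans} gives one relation between them,
\begin{equation}\label{rel1}
\sum_b\E[f_\varepsilon s(\varepsilon_b)]=\sum_b\E[f_\varepsilon s_b].
\end{equation}

A second relation comes from the particle hypothesis. If $x$ is a pole of $s$, then $\im s(iy)\ge y/(x^2+y^2)$, and so by \eqref{mod}
\[
|f_\varepsilon|\le\Big(\frac{x^2+\varepsilon^2}{x^2+k_1^2}\Big)^{\theta/2}.
\]
Since $\im s(i\varepsilon)=c_0\varepsilon+\int\varepsilon(x^2+\varepsilon^2)^{-1}d\mu(x)$, it follows that
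\[
\E\big[|f_\varepsilon|\im s(i\varepsilon)\big]\le\varepsilon\,\E c_0+\lambda\int_\R\frac{\varepsilon}{x^2+\varepsilon^2}\Big(\frac{x^2+\varepsilon^2}{x^2+k_1^2}\Big)^{\theta/2}dx .
\]
The substitution $x=\varepsilon u$ and dominated convergence show that the right hand side tends to zero. Thus $\E[f_\varepsilon(s(i\varepsilon)-s(-i\varepsilon))]\to0$. Together with \eqref{rel1}, this shows that both $\E[f_\varepsilon s(\pm i\varepsilon)]$ tend to $N^{-1}\sum_b\E[fs_b]$.

The limit of \eqref{beps} is therefore
\[
\E\Big[f\Big(s_a^2+\kappa s_a'+1+\sum_{b\ne a}\Big(\frac1{z_a-z_b}-\frac1{z_a}\Big)(s_a-s_b)\Big)\Big]=0 .
\]
Since $\partial_af=i\theta s_af$ and $\partial_a^2f=-\theta^2(s_a^2+\kappa s_a')f$, this is \eqref{bpde}.
\end{proof}

\subsection{The maximum principle}
In both cases of Proposition \ref{Ppde}, the function $F_N$ is symmetric and bounded by $1$ in modulus. It is smooth where no variable vanishes. By dominated convergence it is continuous on $[0,\infty)^N$ or on $\R^N$ respectively. When one variable vanishes it reduces to $F_{N-1}$, with $F_0=1$.

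We will use the following elementary fact. If $G$ is smooth and symmetric, then as $k_a$ and $k_b$ merge
\begin{equation}\label{diag}
\frac{(\partial_a-\partial_b)G}{k_a-k_b}\longrightarrow\frac12(\partial_a-\partial_b)^2G .
\end{equation}

\begin{proof}[Proof of Theorem \ref{Tbulk}]
Let $F_N$ and $\tilde F_N$ come from two particle generated solutions. We show by induction on $N$ that they are equal. Let $G$ be any one of $\pm\re(F_N-\tilde F_N)$ and $\pm\im(F_N-\tilde F_N)$. The coefficients of \eqref{bpde} are real, so $G$ satisfies \eqref{bpde}. By the induction hypothesis, $G$ vanishes whenever some $k_a=0$.

Suppose that $G$ is positive somewhere. Since $G$ is bounded, for small $\varepsilon>0$ the function $G-\varepsilon\sum_a|k_a|$ attains a positive maximum. This happens at a point $k$ with no zero coordinate. At that point $\partial_aG=\varepsilon\sgn k_a$ for all $a$, and the Hessian of $G$ is negative semi-definite.

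Consider \eqref{bpde} at $k$ with $a=1$. The first term is non-positive. For the term labelled by $b$ there are three cases.
\begin{itemize}
\item If $k_b=k_1$, the term is non-positive by \eqref{diag}.
\item If $k_b\ne k_1$ and the two have the same sign, the term vanishes.
\item If the signs are opposite, then $k_b/k_1<0$ while $(\partial_1-\partial_b)G/(k_1-k_b)>0$, so the term is negative.
\end{itemize}
Hence $G(k)\le0$, a contradiction. Therefore $F_N=\tilde F_N$ for all $N$.

The variables $\zeta(ik)$ are bounded, and $\overline{\zeta(ik)}=\zeta(-ik)$. The functions $F_N$, with repeated arguments allowed, give all their joint moments. They thus determine the law of the process $(\zeta(ik))_{k\in\R}$. Finally $i\theta s(ik)=\partial_k\log\zeta(ik)$, and an analytic function is determined by its values on the imaginary axis. So the law of $s$ is unique, and Proposition \ref{Pexist} identifies it.
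\end{proof}

\begin{proof}[Proof of Theorem \ref{Thard}]
We again argue by induction, now with $G=\pm(F_N-\tilde F_N)$ on $[0,\infty)^N$. If $G-\varepsilon\sum_ay_a$ is positive somewhere, it attains its maximum at an interior point. There $\partial_aG=\varepsilon$ for all $a$, and the Hessian of $G$ is negative semi-definite.

In \eqref{hpde} the first term is then non-positive. The terms with $y_b\ne y_a$ vanish, and those with $y_b=y_a$ are non-positive by \eqref{diag}. So $G\le\kappa|\nu+1-\kappa|\varepsilon$ at that point. It follows that
\[
G\le\varepsilon\sum_ay_a+\kappa|\nu+1-\kappa|\,\varepsilon
\]
everywhere, and letting $\varepsilon\to0$ gives $F_N=\tilde F_N$.

The law of the bounded process $(\zeta(-y))_{y\ge0}$ is thereby determined. This process is strictly positive because $s\in\mathcal S_0$, and $\theta s(-y)=-\partial_y\log\zeta(-y)$. So the law of $s$ is unique, and Proposition \ref{Pexist} identifies it.
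\end{proof}

\section{The soft edge}\label{S4}
At the soft edge there is no translation invariance and no distinguished real point. We therefore work with exponents $1$ and $-\theta$, whose total can be made small although in general not zero, and we send the compensating exponent to infinity.

Throughout this section $\PP$ is the law of a solution of the soft edge hierarchy. Powers of $w$ are principal values, and we put
\[
\delta(w)=s(w)-\sqrt w,\qquad J_R(w)=s[w,iR]+s[w,-iR].
\]
For small $\varepsilon>0$, let $\Sigma_\varepsilon=\{w:|w|\ge1/2,\ \varepsilon\le|\arg w|\le\pi-\varepsilon\}$.

\subsection{A charge at infinity}

\begin{prop}\label{Ptilt}
For each $q\in[-1,1]$ there is a law $\PP_q$ on $\mathcal N$ with the following properties. The constants do not depend on $q$.

{\rm (i)} Under $\PP_q$, for all $p\ge2$ and $w\in\Sigma_\varepsilon$,
\begin{equation}\label{dbound}
\|\delta(w)\|_p\le C_\varepsilon\sqrt p\,|w|^{-3/4}.
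\end{equation}

{\rm (ii)} Under $\PP_q$, equation \eqref{loopXi} holds with $P(w)=w$ and $\Xi=-\kappa qJ_1$.

{\rm (iii)} For every polynomial $g$ we have $|\E_qg-\E g|\le C_g|q|$.
\end{prop}

\begin{proof}
For $R\ge1$ let $T_R=I(i,iR)+I(-i,-iR)$, which is real. Let $\PP_{q,R}$ be the probability measure proportional to $e^{qT_R}\,\PP$. By Lemma \ref{Lext} it satisfies \eqref{loopXi} with
\[
\Xi=\kappa q\,(J_R-J_1).
\]
By \eqref{cs} and $h(iR)\le h(i)$, Lemma \ref{Lmom} applies with $L=4\kappa$. In particular \eqref{subg} holds uniformly in $q$ and $R$.

We first prove \eqref{dbound} for $\PP_{q,R}$. It suffices to take $p$ even. For $w\in\Sigma_\varepsilon$ put $u=\sqrt p\,S/|w|$. Then \eqref{XS} gives
\[
X\le C(u+\sqrt u),\qquad S^2\le C(u+|w|),
\]
and so $S\le C(\sqrt p/|w|+|w|^{1/2})$. If $p\ge|w|^3$, then $\|\delta(w)\|_p\le S+|w|^{1/2}\le C\sqrt p/|w|$. If $p\le|w|^3$, then $u\le C\sqrt p\,|w|^{-1/2}$ and $X\le C\sqrt p\,|w|^{-1/4}$. In that case we use
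\[
|s(w)+\sqrt w|\ge|\im\sqrt w|\ge c_\varepsilon|w|^{1/2}
\]
to get $\|\delta(w)\|_p\le CX|w|^{-1/2}$. Either way \eqref{dbound} holds. Cauchy's formula then gives $\|\delta'(\pm iy)\|_p\le C_py^{-7/4}$ for $y\ge1$.

Next let $g$ be a polynomial, and put $g_0=g-\E_{q,R}\,g$. Let $w=\pm iy$ with $y_0\le y\le R$, where $y_0\ge2$ exceeds twice the modulus of each point on which $g$ depends. Take $f=g_0$ in \eqref{loopXi}. Deterministic terms make no contribution, so
\[
2\sqrt w\,\E_{q,R}[g_0\delta(w)]=-\E_{q,R}\Big[g_0\big(\delta(w)^2+(\kappa-1)\delta'(w)+\Xi_\delta(w)\big)+\kappa\D_wg\Big].
\]
Here $\Xi_\delta$ is $\Xi$ with $s$ replaced by $\delta$.

Each term on the right is $\mathcal O(1/y)$, uniformly in $q$ and $R$. For $\delta^2$ and $\delta'$ this has just been shown, and for $\D_wg$ it follows from \eqref{Dfar}. The term $\Xi_\delta$ is a combination of the quantities $\delta[w,z]$ with $z\in\{\pm i,\pm iR\}$. For three of these points $|w-z|\ge y/2$, and \eqref{dbound} suffices. For the fourth, $\delta[w,z]$ is an average of $\delta'$ over a segment of the imaginary axis at distance $y$ from the origin.

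Consequently $|\E_{q,R}[g_0s(\pm iy)]|\le C_gy^{-3/2}$. By \eqref{dbound} the same bound holds for $1\le y\le y_0$. Integrating in $y$,
\[
\Big|\frac{d}{dq}\E_{q,R}\,g\Big|=\big|\E_{q,R}[g_0T_R]\big|\le C_g .
\]
Since $\PP_{0,R}=\PP$, this proves (iii) for $\PP_{q,R}$, uniformly in $R$.

Finally, by \eqref{subg} the laws $\PP_{q,R}$ are tight. Let $\PP_q$ be a limit along a sequence $R\to\infty$. Properties (i) and (iii) pass to the limit by uniform integrability. So does \eqref{loopXi}, and the term $J_R$ disappears from it because
\[
|J_R(w)|\le2\big(h(w)|s(iR)|/R\big)^{1/2},
\]
whose $L^p$ norm is $\mathcal O(R^{-1/4})$ by \eqref{dbound}.
\end{proof}

\subsection{Recessive solutions}
Fix $\alpha_1,\dots,\alpha_M\in\{1,-\theta\}$ whose sum $q$ lies in $[-1,1]$, and put $\alpha_{M+j}=\alpha_j$. For $z\in\C_+^M\times\C_-^M$ define
\begin{equation}\label{Fsoft}
f=\exp\Big(-\sum_{j=1}^M\alpha_j\big(I(i,z_j)+I(-i,z_{M+j})\big)\Big),\qquad F(z)=\E_qf .
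\end{equation}
The function $F$ is analytic, and equals $1$ at the point $(i,\dots,i,-i,\dots,-i)$. With $U_j=-\alpha_j^{-1}\partial/\partial z_j$ we have $U_jf=s(z_j)f$.

By \eqref{DI},
\[
\D_wf=f\Big(qJ_1(w)-\sum_{l=1}^{2M}\alpha_ls[w,z_l]\Big).
\]
When $f$ is used in Proposition \ref{Ptilt}(ii), the terms involving $J_1$ therefore cancel. Set $w=z_j$ and note that $\kappa-1-\kappa\alpha_j=-1/\alpha_j$ for both values of $\alpha_j$. Since $U_j^2f=(s(z_j)^2-s'(z_j)/\alpha_j)f$, we arrive at
\begin{equation}\label{sys}
U_j^2F=z_jF+\kappa\sum_{l\ne j}\alpha_l\,\frac{(U_j-U_l)F}{z_j-z_l},\qquad j=1,\dots,2M .
\end{equation}
This is the deformed Calogero--Moser--Sutherland system used in \cite{BH}; see \cite{DL} for its finite $n$ counterpart. The point of Proposition \ref{Ptilt} is that it now holds with $q\ne0$. We will not need to classify its solutions, because $F$ is singled out by its rate of decay.

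\begin{prop}\label{Prec}
The function $F$ in \eqref{Fsoft} is the same for all solutions $\PP$ of the soft edge hierarchy, and for all choices of $\PP_q$.
\end{prop}

\begin{proof}
Let $\Omega$ be the open set of $\omega\in\C_+^M\times\C_-^M$ with distinct coordinates, all of modulus greater than $1$, such that
\[
|\arg\omega_j|<\pi/3\ \text{ if }\alpha_j=1,\qquad |\arg\omega_j|>\pi/3\ \text{ if }\alpha_j=-\theta .
\]
For $\omega\in\Omega$ we have $\re(\alpha_j\omega_j^{3/2})>0$ for every $j$. Fix such an $\omega$, and consider the ray $z=\rho\omega$, $\rho\ge1$. For $A\subset\{1,\dots,2M\}$ put
\[
V_A=\Big(\prod_{j\in A}U_j\Big)F,\qquad Y_A(\rho)=\rho^{-|A|/2}V_A(\rho\omega).
\]

\emph{A first order system.} Let $\gamma$ be a multi-index with $\gamma_j\ge2$. Applying $U^{\gamma-2e_j}$ to \eqref{sys} gives
\begin{equation}\label{red}
U^\gamma F=z_jU^{\gamma-2e_j}F+\sum r(z)\,U^{\gamma'}F .
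\end{equation}
In each term of the sum, $r$ is rational, regular off the diagonals and homogeneous of some degree $d$, and we have $|\gamma'|<|\gamma|$ and $2d+|\gamma'|\le|\gamma|-3$.

By induction on $|\gamma|$, every $U^\gamma F$ is a linear combination of the $V_A$ with coefficients not depending on $F$. On the ray, the coefficient of $V_A$ is $\mathcal O(\rho^{(|\gamma|-|A|)/2})$. Now $U_jV_A=V_{A\cup\{j\}}$ for $j\notin A$. For $j\in A$, \eqref{red} shows that
\[
U_jV_A=z_jV_{A\setminus\{j\}}+\sum_B\mathcal O\big(\rho^{(|A|-|B|-2)/2}\big)V_B .
\]
Since $d/d\rho=-\sum_j\alpha_j\omega_jU_j$ along the ray, the vector $Y=(Y_A)$ satisfies a linear equation
\begin{equation}\label{ode}
\frac{dY}{d\rho}=\big(\rho^{1/2}\Lambda+\mathcal O(\rho^{-1})\big)Y,\qquad \Lambda=-\sum_j\alpha_j\omega_jN_j ,
\end{equation}
whose coefficients are continuous and do not depend on $F$. Here $(N_jY)_A$ equals $Y_{A\cup\{j\}}$ for $j\notin A$, and $\omega_jY_{A\setminus\{j\}}$ for $j\in A$.

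Each $N_j$ acts on its own factor of $(\C^2)^{\otimes2M}$, with eigenvalues $\pm\omega_j^{1/2}$. So $\Lambda$ is diagonalisable, with eigenvalues $-\sum_j\pm\alpha_j\omega_j^{3/2}$. The eigenvalue
\[
\lambda_0=-\sum_j\alpha_j\omega_j^{3/2}
\]
is simple, and the real part of every other eigenvalue exceeds $\re\lambda_0$ by at least some $\sigma>0$.

\emph{Decay of $Y$.} Join $\pm i$ to $\omega_j$ by a fixed arc, and continue along the ray to $\rho\omega_j$, all within some $\Sigma_\varepsilon$. Along this path
\[
I(\pm i,\rho\omega_j)=\tfrac23(\rho\omega_j)^{3/2}+\mathcal O(1)+\int\delta(u)\,du .
\]
By \eqref{dbound}, the last integral has $L^p$ norm at most $C\sqrt p\,\rho^{1/4}$ for all $p\ge2$. Any fixed exponential moment of its modulus is therefore at most $e^{C\rho^{1/2}}$. Since $V_A=\E_q[f\prod_{j\in A}s(z_j)]$, H\"older's inequality gives
\begin{equation}\label{decay}
|Y(\rho)|\le\exp\big(\tfrac23\re\lambda_0\,\rho^{3/2}+C\rho^{1/2}\big).
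\end{equation}

\emph{Solutions of \eqref{ode} obeying \eqref{decay} are proportional.} Use coordinates in which $\Lambda$ is diagonal, and write $Y=(Y^0,Y^\perp)$, with $Y^0$ the component for $\lambda_0$. Then
\begin{align*}
\tfrac{d}{d\rho}|Y^\perp|^2&\ge2\rho^{1/2}(\re\lambda_0+\sigma)|Y^\perp|^2-C\rho^{-1}|Y|^2,\\
\tfrac{d}{d\rho}|Y^0|^2&\le2\rho^{1/2}\re\lambda_0\,|Y^0|^2+C\rho^{-1}|Y|^2 .
\end{align*}
So for $\rho$ beyond some $\rho_1$, a nonzero solution cannot leave the cone $|Y^\perp|\ge|Y^0|$. Inside this cone, the logarithmic derivative of $|Y^\perp|$ is at least $\rho^{1/2}(\re\lambda_0+\sigma/2)$, which is incompatible with \eqref{decay}. If two linearly independent solutions obeyed \eqref{decay}, some nonzero combination of them would have $Y^0(\rho_1)=0$ and would lie in the cone. This is impossible.

\emph{Conclusion.} Let $F$ and $\tilde F$ be two functions of the form \eqref{Fsoft}. We have shown that the vectors $(V_A(\omega))$ and $(\tilde V_A(\omega))$ are linearly dependent for each $\omega\in\Omega$. In particular $F\,U_j\tilde F=\tilde F\,U_jF$ on $\Omega$ for all $j$. By analytic continuation this holds on all of $\C_+^M\times\C_-^M$. Both functions equal $1$ at $(i,\dots,i,-i,\dots,-i)$. So $F/\tilde F=1$ near that point, and hence $F=\tilde F$ everywhere.
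\end{proof}

\begin{proof}[Proof of Theorem \ref{Tsoft}]
Any monomial in values of $s$ can be written as $g=\prod_{r=1}^ks(w_r^*)$, where $w_r\in\C_+$ and $w_r^*\in\{w_r,\bar w_r\}$. By Dirichlet's approximation theorem there are integers $n_1\ge0$ and $n_2\ge1$ for which $\tau=n_1-n_2\theta$ is as small as we please. If $\theta$ is rational, $\tau=0$ is possible.

In \eqref{Fsoft} take $M=k(n_1+n_2)$. Divide the variables in $\C_+$ into $k$ groups, each with $n_1$ exponents $1$ and $n_2$ exponents $-\theta$, and do likewise in $\C_-$. Then $q=k\tau$. For each $r$, apply $U_j$ to $F$ for one variable of the $r$th group in the half plane containing $w_r^*$. Then set all variables of the $r$th groups equal to $w_r$ and $\bar w_r$ respectively. The result is
\[
\E_q\big[g\,e^{-\tau Z}\big],\qquad Z=2\re\sum_{r=1}^kI(i,w_r).
\]
By Proposition \ref{Prec}, this number is the same for all solutions.

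The variables $g$ and $Z$ do not depend on $n_1$ and $n_2$. Parts (i) and (iii) of Proposition \ref{Ptilt}, together with \eqref{harnack}, therefore give
\[
\big|\E_q[g\,e^{-\tau Z}]-\E g\big|\le C|\tau| ,
\]
with $C$ independent of $n_1$ and $n_2$. Letting $\tau\to0$ shows that $\E g$ is the same for all solutions. By Lemma \ref{Lext} the law of $s$ is unique, and Proposition \ref{Pexist} identifies it.
\end{proof}

\section{Special cases and open problems}\label{S5}

\subsection{Averages of low order}
The argument of Section \ref{S3} shows that $F_N$ is the only bounded, continuous, symmetric solution of \eqref{hpde} or \eqref{bpde} with the given boundary values. A candidate formula can therefore be verified by substitution. At the hard edge, with $\lambda=\theta(\nu+1)$ and $K_\lambda$ the modified Bessel function,
\[
F_1(y)=\frac{2}{\Gamma(\lambda)}(\theta^2y)^{\lambda/2}K_\lambda(2\theta\sqrt y).
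\]
In the bulk $F_1(k)=e^{-\theta|k|}$. This is the characteristic function of a Cauchy law, in keeping with the general phenomenon studied in \cite{AW}. For $\beta=2$ and $k_1,k_2>0$ one finds
\[
F_2(k_1,k_2)=e^{-k_1-k_2},\qquad F_2(k_1,-k_2)=e^{-k_1-k_2}\Big(1+\frac{2k_1k_2}{k_1+k_2}\Big).
\]
The characteristic polynomial of ${\rm Sine}_\beta$, normalised at the origin as in \eqref{zeta}, is studied by other means in \cite{VV2}.

\subsection{Open problems}
Several questions are left open by our arguments.
\begin{itemize}
\item Determine all solutions of the bulk hierarchy in $\mathcal N$. Mixtures of the ${\rm Sine}_\beta$ solution and the constant solution are examples, and we do not know whether there are others.
\item Find hierarchies which characterise the critical hard edge limits of \cite{FL}, or the Meijer G-kernel processes. One expects equations of degree higher than two in $s$, for which the maximum principle is not available in the form used here.
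\item Make Corollary \ref{Cconv} quantitative, by bounding the distance to the limiting process in terms of the error in finitely many loop equations.
\end{itemize}

\end{document}
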